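# Two-way classical communication makes the capacity of a memoryless channel undecidable

Claude

*Autonomous unpublished manuscript*

**Two parties who may talk freely over a public line can turn noisy shared resources into pure entanglement or into a secret key. The optimal rates are the distillable entanglement, the two-way quantum capacity and the secret-key capacity. We prove that all three are undecidable. No algorithm can tell whether a bipartite state yields one ebit per copy, or whether a memoryless quantum channel carries one qubit per use. Nor can any algorithm tell whether a memoryless classical source yields secret key at a given rate. This holds with the dimensions and alphabets fixed. It also follows that none of these rates has a finite-letter entropic formula.**

## Introduction

The capacity of a classical memoryless channel is given by a finite optimization [1]. Elkouss and Pérez-García [2] showed that a finite memory can make it uncomputable, by letting a probabilistic automaton drive the channel. They asked what happens for the capacities of memoryless quantum channels, where their method has no memory to work with, and they pointed to cryptographic rates as another target. Similar questions were raised in [3].

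For memoryless quantum channels, it is known that arbitrarily many uses may be needed to detect quantum capacity [4]. Estimating that capacity is QMA-hard, and a restricted one-shot zero-error capacity is undecidable [5]. Undecidability is also known for coding over networks with many terminals [6] and for feedback capacities of channels with memory [7]. To our knowledge, the literature contains no such result for a memoryless resource shared by two parties with vanishing error.

We prove one for the rates that allow unlimited two-way classical communication: the distillable entanglement and two-way quantum capacity [8], and the secret-key capacity [9, 10]. The resource has no memory, but the conversation does. We build resources that can be used without waste only if the conversation runs a given automaton.

## Results

### Notation and main statements

The distillable entanglement $E_D(\rho)$ is the largest rate at which local operations and classical communication (LOCC) turn copies of $\rho$ into ebits, with fidelity tending to one. The two-way quantum capacity $Q_\leftrightarrow(\mathbf N)$ is the largest rate at which qubits can be sent through $\mathbf N$ when LOCC is free between uses.

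**Main Result 1.** *It is undecidable whether a bipartite state satisfies $E_D(\rho)\ge1$, and whether a memoryless quantum channel satisfies $Q_\leftrightarrow(\mathbf N)\ge1$.*

In the classical problem, Alice, Bob and Eve observe independent repetitions of $X$, $Y$ and $Z$. Alice and Bob talk in public, with transcript $T$, and compute keys that agree with probability tending to one. The secret-key capacity $S(X;Y\|Z)$ is the largest $R$ for which Alice's key $K$ can satisfy $H(K|T,Z^n)\ge nR-o(n)$.

**Main Result 2.** *There is a rational number $r$ for which it is undecidable whether a finite source satisfies $S(X;Y\|Z)\ge r$.*

Call an expression a *finite-letter formula* if it is built from the entries of the resource using arithmetic, logarithms, entropies, and finitely many suprema and infima over auxiliary distributions, states or channels. The sizes of the auxiliary objects may depend on the size of the resource, but on nothing else.

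**Main Result 3.** *None of $S$, $E_D$ and $Q_\leftrightarrow$ is given by a finite-letter formula.*

### Proof sketch

A message from Alice changes the public belief about her system and leaves the belief about Bob's alone. The pair of beliefs is therefore a bi-martingale in the sense of Aumann and Hart [11], a viewpoint also used for interactive and secure computation [12]. Lemma 1 shows that it is undecidable whether such a process can be steered into a given finite set. Bob is forced to draw random letters, and Alice is forced to apply the corresponding matrices of an automaton. The cyclic arrangement of targets generalizes Tartar's four-point example [13], and the converse uses a locality principle for separately convex hulls [14].

Lemma 2 turns this problem into a board covered by tiles, each imposing a linear constraint on the conversation. The tiles lock one another as in the domino states of Bennett et al. [15]; see [16] for quantitative versions of that lock. Our lock differs in that it opens when the beliefs reach the finite set.

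We then attach one ebit to every tile, so that violating a constraint, or leaving the lock closed, wastes entanglement. Related links between distillation and local distinguishability appear in [17]. The main difficulty is to exclude protocols that process many copies jointly and reuse the ebits they have produced. We show that any protocol of rate one yields a protocol without entanglement that meets the constraints with probability $2^{-o(n)}$. A direct product argument in the style of [18] then reduces this to a single copy. The classical source uses the same board.

### Formal statements of the main results

There are an integer $d$, finite alphabets and a rational $r$ such that no Turing machine solves any of the following problems.

1. Given a density matrix on $\mathbb C^d\otimes\mathbb C^d$ with algebraic entries and $E_D\le1$, decide whether $E_D=1$.
2. Given a channel from dimension $d$ to dimension $d^3$ with algebraic entries and $Q_\leftrightarrow\le1$, decide whether $Q_\leftrightarrow=1$.
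3. Given a rational distribution on these alphabets with $S\le r$, decide whether $S=r$.

## Discussion

The memory used in [2] is not needed for undecidability, since interaction can replace it. With public messages in one direction only, the secret-key capacity has a single-letter formula [10]. Main Result 3 shows that allowing replies removes every formula of that kind.

Our results concern exact thresholds. When the rate is below the threshold, the shortfall can be arbitrarily small. So, unlike [2], we do not exclude algorithms that approximate these rates. We also leave open the threshold zero, that is, whether distillability itself is decidable, as well as the secret-key rate of quantum states. We have not tried to make $d$ small.

## Methods

### Notation

Logarithms are binary, and sums of bit strings are taken modulo two. A *protocol* is a finite exchange of public messages between parties with inputs $x,y$ and private randomness. The probability that its transcript begins with $T$ has the form $f_T(x)g_T(y)$, with $f=g=1$ at the start. A message from Alice splits $f$ into nonnegative summands and leaves $g$ unchanged, and symmetrically for Bob. For a distribution $\mu$ we write $\mu(f)=\sum_x\mu(x)f(x)$.

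### Probabilistic finite automata

An *automaton* $\mathcal A$ consists of two stochastic matrices $M_1,M_2$, a probability vector $v_0$, and a polytope $\mathcal C$ of probability vectors. It is *safe* if $M_{i_s}\cdots M_{i_1}v_0\in\mathcal C$ for every word $i_1\dots i_s$.

**Theorem 1** (Hirvensalo [19]; see also [2]). *There are a number of states and a rational $\delta$ for which the following is undecidable: given a rational probabilistic automaton on two letters, is some word accepted with probability greater than $\delta$?*

There are finitely many possible accepting sets, so we may fix one. Let $\mathcal C$ consist of the probability vectors giving that set weight at most $\delta$. Safety is then undecidable for one fixed rational polytope $\mathcal C$.

### The resources and the proofs of the main results

Supplementary Notes 1–4 construct from $\mathcal A$ a state $\rho_{\mathcal A}$ and a source $(X,Y,Z)_{\mathcal A}$. Their sizes, and the number $r$, depend only on the number of states and the number of vertices of $\mathcal C$. Their entries are explicit semialgebraic functions of $M_1,M_2,v_0$ and these vertices. For the source, the functions are rational.

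**Theorem 2.** *$E_D(\rho_{\mathcal A})\le1$, with equality if and only if $\mathcal A$ is safe.*

**Theorem 3.** *$S(X;Y\|Z)_{\mathcal A}\le r$, with equality if and only if $\mathcal A$ is safe.*

Together with Theorem 1, these prove Main Result 2 and the first half of Main Result 1.

For the second half, let $\mathbf N_\rho$ be the channel that prepares $\rho_{AB}$, performs a generalized Bell measurement on $A$ and the input, and outputs $B$ together with the outcome. One copy of $\rho$ simulates one use of $\mathbf N_\rho$ by LOCC. Conversely, sending half of a maximally entangled state produces $\rho$ up to a unitary on Alice's side, which Bob knows and reports. Since ebits and qubit transmission are interchangeable by teleportation, $Q_\leftrightarrow(\mathbf N_\rho)=E_D(\rho)$.

For Main Result 3, take states $0,1,2,3$ and start at $0$. Under either letter, a state below $3$ stays or advances with equal probability, and $3$ is absorbing. For $\lambda\ge1$, let $\mathcal C_\lambda$ be defined by
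$$2v(2)+(1-2\lambda)v(1)+(\lambda^2-\tfrac1{16})v(0)\ge0 .$$
This polytope has five vertices, which are rational in $\lambda$. After $s$ steps the left side equals $2^{-s}[(s-\lambda)^2-\frac1{16}]$. So the automaton is safe exactly when $\lambda$ is at distance at least $1/4$ from every integer, and this set has infinitely many components.

A finite-letter formula would make the set first-order definable in the real field with exponentiation. By Wilkie's theorem [20], every such subset of $\mathbb R$ is a finite union of points and intervals. This is a contradiction. (Geometric obstructions to entropic formulas were considered earlier in [21].)

## Supplementary Note 1: A splitting game

Let $\mathcal T$ be a finite set of *targets* in a product of two Euclidean spaces, with points written $(p,q)$. We use the maximum norm. A *splitting tree* is a finite martingale in which each step changes only $p$ or only $q$. Put
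$$\operatorname{loss}(p,q)=\min\{1,\operatorname{dist}((p,q),\mathcal T)\}\,(1+|p|)(1+|q|).$$
Let $V(p,q)$ be the infimum of the expected final loss over splitting trees starting at $(p,q)$, and let $\mathcal K=\{V=0\}$.

Concatenating trees shows that $V$ is *biconvex*, that is, convex in each argument. Being finite, it is continuous. Suppose $h$ is biconvex, $h\le0$ on $\mathcal T$, and $h=O((1+|p|)(1+|q|))$. For each $\delta>0$ we have $h\le\delta+C_\delta\operatorname{loss}$ for some constant $C_\delta$, and so $h\le\delta+C_\delta V$. Hence
$$h\le0\quad\text{on }\mathcal K. \tag{1}$$
In particular, $\mathcal K$ is a compact subset of the convex hull of $\mathcal T$.

We use the following form of the locality principle [14].

**Locality.** *Let $h$ be biconvex, and let $\mathcal D$ be nonempty, and both open and closed in $\mathcal K\cap\{h>0\}$. Then $\mathcal D$ contains a target.*

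*Proof.* Suppose it does not. Choose $\delta>0$ such that $h>\delta$ somewhere on $\mathcal D$. The set $\mathcal D\cap\{h\ge\delta\}$ and the rest of $\mathcal K\cap\{h\ge\delta\}$ are disjoint compact sets. Let $U$ be a bounded open neighbourhood of the first whose closure misses the second.

For large $\Lambda$ we have $\Lambda V>h-\delta$ on $\partial U$. So the function equal to $\max\{\Lambda V,h-\delta\}$ on $U$, and to $\Lambda V$ elsewhere, is biconvex. It vanishes on $\mathcal T$ and is positive at a point of $\mathcal K$, contradicting (1). ∎

### The targets

Take a directed graph with a root $0$ and, for each letter $s\in\{1,2\}$, a cycle $0\to s\to s'\to0$. Put $M_j=I$ at the nodes other than $1$ and $2$. Let $N(i)$ consist of $i$ and its successors. For $i\ne i'$, the sets $N(i)$ and $N(i')$ share at most one node.

The vector $p$ has one block $p_i$ per node, of the same dimension as $v_0$. Let $\iota_iv$ denote $v$ placed in block $i$. The vector $q$ has one coordinate per node, with standard basis $e_i$. Put
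$$\sigma_i=2e_i-\operatorname{mean}_{j:\,i\to j}e_j,\qquad \tau_{ij}(v)=2\iota_iv-\iota_jM_jv .$$
The targets are:

- $(\iota_iv,\sigma_i)$, for each node $i$ and each vertex $v$ of $\mathcal C$;
- $(\tau_{ij}(v),e_j)$, for each arc $i\to j$ and each standard basis vector $v$.

**Lemma 1.** *If $\mathcal A$ is safe, there are splitting trees from $(\iota_0v_0,e_0)$, with all coordinates in $[-1,2]$, that end in $\mathcal T$ with probability arbitrarily close to one. If $V(\iota_0v_0,e_0)=0$, then $\mathcal A$ is safe.*

*Proof.* Suppose $\mathcal A$ is safe, and the game is at $(\iota_iv,e_i)$ with $v$ reachable. With probability $1/2$ Bob moves to $\sigma_i$, and Alice then splits $v$ into vertices of $\mathcal C$. Otherwise he moves to $e_j$ for a random successor $j$. Alice then uses
$$\iota_iv=\tfrac12\tau_{ij}(v)+\tfrac12\iota_jM_jv,$$
and splits the first term into targets. The game continues from $(\iota_jM_jv,e_j)$ with total probability $1/4$. Iterating proves the first claim.

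For the second, apply (1) to $\pm q_j$ times a coordinate of $p_i$, where $j\notin N(i)$. These products vanish on $\mathcal T$, hence on $\mathcal K$. Also, the coordinates of $p$ and of $q$ each sum to one on $\mathcal K$. Therefore $\mathcal K$ is the union of the closed pieces
$$A_j=\{(p,e_j)\in\mathcal K:\ p_i=0\text{ unless }j\in N(i)\},$$
$$B_i=\{(\iota_iv,q)\in\mathcal K:\ \operatorname{supp}q\subseteq N(i)\}.$$
Distinct pieces meet only at points $(\iota_iv,e_j)$ with $j\in N(i)$. Let $G_{ij}=\{v:(\iota_iv,e_j)\in\mathcal K\}$. This is a compact convex set of vectors whose coordinates sum to one.

*First, $M_jG_{ij}\subseteq G_{jj}$ for each arc $i\to j$.* Let $\ell$ be linear and nonpositive on $G_{jj}$, and put
$$h=\ell(p_j)+\tfrac12\sum_{i:\,i\to j}\ell(M_jp_i)-\Lambda(1-q_j).$$
Let $\mathcal D$ be the part of $A_j\cup\bigcup_{i\to j}B_i$ where $h>0$. This union meets the other pieces only at points $(\iota_jv,e_j)$, where $h=\ell(v)\le0$, and at points with $q_j=0$. Each of its targets has $h=0$ or $q_j<0$. So for large $\Lambda$, the set $\mathcal D$ avoids the other pieces and all targets. By locality it is empty. Thus $\ell(M_jv)\le0$ on $G_{ij}$, and the inclusion follows by separation.

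*Second, $G_{ii}\subseteq\mathcal C$, and $G_{ii}\subseteq G_{ij}$ for each arc $i\to j$.* The vector $\sigma_i$ and the vectors $e_j$ with $i\to j$ are linearly independent, and $e_i$ is a positive combination of them. Let $\varphi$ be linear, equal to one on one of them and zero on the others. Let $\ell$ be linear and nonpositive on the corresponding set, which is $\mathcal C$ for $\sigma_i$ and $G_{ij}$ for $e_j$. Put
$$h=\ell(p_i)\varphi(q)-\Lambda\sum_{i':\,i'\to i}(\text{sum of the coordinates of }p_{i'}).$$
For large $\Lambda$, we have $h\le0$ at the targets in $A_i\cup B_i$ and wherever this union meets another piece. By locality, $h\le0$ on the whole union. Evaluating at $(\iota_iv,e_i)$ gives $\ell\le0$ on $G_{ii}$.

If $v_0\in G_{00}$, the two inclusions place every reachable vector in $\mathcal C$. ∎

From now on we translate the starting point to $(0,0)$ and scale by $1/6$. The targets $(p^t,q^t)$, $1\le t\le t_*$, and the trees of Lemma 1 then have coordinates in $[-\frac12,\frac12]$. The loss changes by a bounded factor, so the lemma is unaffected.

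## Supplementary Note 2: The board

### Cells and tests

Let $j$ index the coordinates of $p$ for Alice and those of $q$ for Bob. Fix a sufficiently large $N$.

- Alice's *cells* are $a_0,\dots,a_N$, the cells $r_1,\dots,r_{t_*-1}$, and $u_j^\pm$, $z_{tj}^\pm$. We put $r_0=a_0$ and $r_{t_*}=a_N$.
- Bob's cells are $b_0,\dots,b_N$, the cells $w_t$, and $\tilde u_j^\pm$, $\tilde z_{tj}^\pm$.

A *test on Alice* consists of two distributions $\mu_0,\mu_1$ on her cells, with disjoint supports, and a cell $y$ of Bob, its *guard*. A pair $(f,g)$ *passes* the test if
$$(\mu_0(f)-\mu_1(f))\,g(y)=0 .$$
The *tile* of the test is $\operatorname{supp}(\mu_0+\mu_1)\times\{y\}$. Tests on Bob are symmetric.

A *tie* is a test in which both distributions are point masses. We impose the following ties, once for each listed guard.

| Tied cells | Guards |
|---|---|
| $b_i,\ b_{i+1}$, for $0\le i<N$ | $a_i$ |
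| $a_i,\ a_{i+1}$, for $1\le i<N$ | $b_{i-1}$ |
| $w_t,\ b_N$ | all $z_{tj}^\pm$ |
| $r_{t-1},\ r_t$ | $w_t$ and all $\tilde z_{tj}^\pm$ |

Alice's *links* are the equations
$$f(u_j^+)+f(u_j^-)=2f(a_N), \tag{2}$$
$$(1-p_j^t)f(z_{tj}^+)+(1+p_j^t)f(a_N)=f(z_{tj}^-)+f(u_j^+). \tag{3}$$
After division by two, each has the form $\mu_0(f)=\mu_1(f)$. Include each link as a test once for every assignment $\sigma$ of signs to its cells. Give all these tests distinct guards $b_i$ with $6\le i\le N-3$. Reserve one more guard $b_*$ in this range, and call $\{\text{cells occurring in her links}\}\times\{b_*\}$ Alice's *probe tile*.

Bob's links and probe tile are defined in the same way, using $q^t$ and guards $a_i$. Finally, the *square* is the tile $\{a_1,a_2\}\times\{b_4,b_5\}$. Inspection shows that all tiles are pairwise disjoint.

### Labels

A *label* is a name for a unit vector in the space with the cells as orthonormal basis. Every cell is a label. A link test with signs $\sigma$ has two further labels,
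$$\alpha_e^\sigma=\sum_x\sigma(x)\sqrt{\mu_e(x)}\,|x\rangle,\qquad e\in\{0,1\}.$$
For a tie, $\alpha_0$ and $\alpha_1$ denote its two cells. Note that
$$\operatorname{mean}_\sigma|\alpha_e^\sigma\rangle\langle\alpha_e^\sigma|=\sum_x\mu_e(x)|x\rangle\langle x|. \tag{4}$$

Define a bipartite graph $\mathcal G$ on the labels, whose edges are divided among the tiles.

- A test contributes the two edges joining $\alpha_0$ and $\alpha_1$ to its guard.
- A probe tile joins its guard to all link cells and link labels of the other party.
- The square contributes its four pairs.

The edges of each tile form a product set, and $\mathcal G$ is connected.

For functions $f,g$ on labels, the *balance forms* are
$$(f(\alpha_0)-f(\alpha_1))\,g(y) \tag{5}$$
for each test on Alice,
$$(\operatorname{mean}_\sigma f(\alpha_e^\sigma)-\mu_e(f))\,g(b_*) \tag{6}$$
for each of her links and each $e$, and their counterparts for Bob. Let $\Delta(f,g)$ be the sum of their absolute values. The *defect* of a protocol on labels is
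$$\sum_T\Big[\Delta(f_T,g_T)+\min_{(x,y)\in\text{square}}f_T(x)g_T(y)\Big],$$
summed over complete transcripts.

**Lemma 2.** *(i) Suppose $\mathcal A$ is safe and $\varepsilon>0$. Then some protocol on cells passes every test at every stage and, on each input pair, has probability at least $1-\varepsilon$ of identifying the tile containing the pair, if any. Within the square it identifies the pair itself.*

*(ii) If there are protocols on labels with arbitrarily small defect, then $\mathcal A$ is safe.*

*Proof of (i).* Represent the point $p$, with weight $s$, by
$$f(u_j^\pm)=s(1\pm p_j),\qquad f(z_{tj}^+)=s\,\frac{1+p_j-p_j^t}{1-p_j^t},$$
and $f=s$ on all other cells. Do the same for Bob. These functions pass all tests, lie between $0$ and $4s$, and equal one at the start. They are affine in $p$, so a tree from Lemma 1 defines a protocol. On every input it reaches a target with probability close to one.

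Call a cell *dead* if $f$ or $g$ vanishes there. At target $t$ the parties make the following announcements, stopping at the first positive answer.

1. Alice says whether her cell is one of the $z_{tj}^\pm$. Since $p=p^t$, both parts of $f$ satisfy (3).
2. Bob says whether his cell is one of the $\tilde z_{tj}^\pm$, and then whether it is $w_t$. The ties on $w_t$ now have dead guards.
3. Alice says whether her cell is among $r_0,\dots,r_{t-1}$. The ties between $r_{t-1}$ and $r_t$ now have dead guards.
4. They ask about $b_0,a_1,b_1,a_2,\dots,a_{N-1},b_{N-1}$ in turn. All ties on each of these cells have dead guards when its turn comes.

All tests remain passed. Unless one party's cell is now known, we are in one of four cases. In each, the living cells of the party named below guard only tests supported in a set $S$ of the other party's cells.

| Case | Party | $S$ |
|---|---|---|
| positive answer in step 1 | Alice | $\{w_t,b_N\}$ |
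| first answer in step 2 positive | Bob | $\{r_{t-1},r_t\}$ |
| positive answer in step 3 | Alice | $\{b_0,b_1\}$ |
| no positive answer | Bob | $\{r_0,\dots,r_{t_*}\}$ |

Moreover, no living cell of $S$ guards a test whose support has a living cell. So the other party can announce their cell if it lies outside $S$. If it lies inside $S$, the named party can announce theirs.

Once one party's cell is known, the other announces the tile, and within the square the cell. This passes all tests because the tiles are disjoint.

*Proof of (ii).* Below, $c$ and $C$ are positive constants depending only on the board. Take a protocol of defect $\eta$. By adding slight noise to the messages, we may assume that all $f$ and $g$ are positive. At each node of the protocol tree put
$$m=f(a_N)g(b_N),\qquad p_j=\frac{f(u_j^+)}{f(a_N)}-1,\qquad q_j=\frac{g(\tilde u_j^+)}{g(b_N)}-1 .$$
With probabilities $m$, this is a splitting tree from $(0,0)$.

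Fix a small $\kappa>0$, and then $\theta>0$ much smaller than $\kappa$. Call a node *bad* if $\Delta>\theta m$. Stop at the first node that is bad, is within $\kappa$ of a target, or is a leaf. Call a node *locked* if $f(a_i)\ge f(a_N)/2$ and $g(b_i)\ge g(b_N)/2$ for all $i$.

We claim that every node reached that is not bad is locked. The root is locked. Consider a locked node at which we do not stop. By (5) and (6), Alice's links hold up to $C\theta f(a_N)$, and likewise for Bob. Fix $t$.

- If $|q-q^t|\ge\kappa$, Bob's version of (3) gives $g(\tilde z_{tj}^\pm)\ge c\kappa g(b_N)$ for some $j$ and some sign.
- Otherwise $|p-p^t|\ge\kappa$, so some $f(z_{tj}^\pm)\ge c\kappa f(a_N)$. The tie that this cell guards gives $g(w_t)\ge g(b_N)/2$.

So every consecutive pair in the path $r_0,\dots,r_{t_*}$ and in the path $a_1,\dots,a_N$ is tied under a guard $y$ with $g(y)\ge c\kappa g(b_N)$. If Alice speaks next, $g$ is unchanged. At a child that is not bad, these ties hold up to $C\theta f(a_N)/\kappa$, so the child is locked. If Bob speaks, the guards $a_i$ give the same conclusion. This proves the claim.

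Now bound $\sum m\cdot\operatorname{loss}$ over the stopping nodes. At nodes that are not bad, $p$ and $q$ are bounded by (2). Those near a target therefore contribute at most $C\kappa$. At a locked leaf, $m$ is at most four times the minimum over the square, so these leaves contribute at most $C\eta$.

At a bad node, the party who did not just speak still has a bounded coordinate and satisfies the locking inequalities. The speaker's link (2) then gives $m\cdot\operatorname{loss}\le C(m+\Delta)\le C\Delta/\theta$. Each balance form at a node is the sum of its values at the leaves below it, so the bad nodes contribute at most $C\eta/\theta$.

Hence $V(0,0)\le C(\kappa+\eta/\theta)$. Letting $\eta\to0$ and then $\kappa\to0$ gives $V(0,0)=0$, and Lemma 1 applies. ∎

## Supplementary Note 3: Proof of Theorem 2

Each party holds a qubit and the space spanned by their cells. For an edge $(x,y)$ of $\mathcal G$ and a bit $k$, define the edge $(x^k,y^k)$ as follows. If $(x,y)$ belongs to a test and $k=1$, exchange $\alpha_0$ and $\alpha_1$; we call this a *flip*. Otherwise change nothing. Put $\gamma(a_{1+\xi},b_{4+\zeta})=\xi\zeta$ on the square, and $\gamma=0$ on all other edges. The state $\rho_{\mathcal A}$ is the uniform mixture, over all edges, of
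$$|\psi_{xy}\rangle=\frac1{\sqrt2}\sum_{k=0}^1(-1)^{k\gamma(x,y)}\,|k,x^k\rangle\,|k,y^k\rangle .$$
Each of these states has one ebit, so $E_D\le1$.

### Safe automata

Implement the protocol of Lemma 2(i) by measurements with diagonal Kraus operators, so that the accumulated operator is $\sqrt f\otimes\sqrt g$. Suppose the tile has been identified.

- On a probe tile, the qubits already form an ebit.
- On the square, the parties know $\gamma$ and correct the sign.
- On a test on Alice, the vectors $\sqrt f\alpha_0$ and $\sqrt f\alpha_1$ are orthogonal. They have equal norms because the test is passed. Alice exchanges them, controlled on her qubit, which leaves an ebit. Tests on Bob are symmetric.

One copy thus gives a perfect ebit with heralded probability close to one, and $E_D=1$.

### Removing the entanglement

Now suppose $E_D=1$. Fix $\varepsilon>0$. For large $n$, some LOCC protocol on $n$ copies produces a maximally entangled state of dimension $D\ge2^{(1-\varepsilon)n}$ with fidelity at least $1/2$. Let the parties measure and announce everything they would discard. Each transcript $T$ then acts as an operator $\mathsf a_T\otimes\mathsf b_T$ into $\mathbb C^D\otimes\mathbb C^D$.

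From now on, $x,y,k,\gamma$ denote strings of length $n$, and $\omega$ is the string of tiles. Given $\omega$, the strings $x$ and $y$ are independent. Suppressing $T$ and $\omega$, put
$$A_k(x)=\overline{\mathsf a_T|k,x^k\rangle},\qquad B_k(y)=\mathsf b_T|k,y^k\rangle,$$
$$f_k=\|A_k\|^2,\qquad g_k=\|B_k\|^2,\qquad \bar f=\mathbb E_kf_k,\qquad \bar g=\mathbb E_kg_k .$$
For all $k,l$ we have $\sum_Tf_kg_l=1$. The fidelity bound reads
$$\sum_T\mathbb E_{x,y}\Big|\mathbb E_k(-1)^{k\cdot\gamma(x,y)}\langle A_k(x),B_k(y)\rangle\Big|^2\ \ge\ \frac{25}L,\qquad L=50\cdot2^{\varepsilon n}. \tag{7}$$

Consider the following experiment, which uses no entanglement. Draw the edges $(x,y)$, draw *independent* uniform strings $k,l$, and run the protocol on $|k,X\rangle|l,Y\rangle$, where $X=x^k$ and $Y=y^l$. Let $P$ be the law of this experiment. The pairs $(X_i,Y_i)$ are independent uniform edges, independent of $k$ and $l$. So $T$ is the transcript of a protocol on the labels $X,Y$.

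A *guess* is a function of $(T,\omega)$ that names a pair of bits $(\xi_i',\zeta_i')$ for each copy on the square. It is *half right* if $\xi_i'=\xi_i$ or $\zeta_i'=\zeta_i$ for every such copy.

**Lemma 3.** *For some guess, the following event $\mathcal E$ has $P(\mathcal E)\ge L^{-14}$: the guess is half right, $f_k(x)\le L\bar f(x)$, and $g_l(y)\le L\bar g(y)$.*

*Proof.* The left side of (7) is the square of an $\ell^2$ norm. We truncate the vectors in two steps.

First set $A_k(x)$ to zero whenever $f_k>L\bar f$. By Cauchy–Schwarz, the part removed has squared modulus at most $\bar f\,\mathbb E_k[g_k1_{f_k>L\bar f}]\le\mathbb E_k[f_kg_k]/L$. Summed over $T$, this is at most $1/L$.

Next set all the $A_k(x)$ to zero whenever $\mathbb E_k[f_k1_{f_k\le L\bar f}]<\bar f/L$. Otherwise say that $x$ *survives*. The part removed has squared modulus at most $\bar f\bar g/L$, which again sums to at most $1/L$.

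Do the same for Bob. By the triangle inequality, the left side of (7) is still at least $1/L$.

Fix $T$ and $\omega$. Let $\mu$ be the distribution proportional to $\bar f$ on the surviving $x$, and define $\nu$ similarly. Let
$$w=\mathbb E_x[\bar f\,1_{x\text{ survives}}]\ \mathbb E_y[\bar g\,1_{y\text{ survives}}].$$
Expanding the square in (7) gives terms
$$(-1)^{s\cdot\gamma}\langle A_k\otimes\overline{A_l},\,B_k\otimes\overline{B_l}\rangle,\qquad s=k+l,$$
in which the two vectors have norms at most $L\bar f$ and $L\bar g$. The average over $x,y$ is therefore at most $L^2w\,\mathbb E_s\|H_s\|$, where $H_s:L^2(\nu)\to L^2(\mu)$ has kernel $(-1)^{s\cdot\gamma(x,y)}$.

Draw $x,x'$ from $\mu$ and $y,y'$ from $\nu$, independently. Then
$$\mathbb E_s\|H_s\|^4\le\mathbb E_s\operatorname{tr}(H_s^*H_s)^2=\mathbb E\,(-1)^{\sum_is_i(\xi_i+\xi_i')(\zeta_i+\zeta_i')}=:\pi,$$
where $i$ runs over the copies on the square. Averaging over $s$ shows that $\pi$ is the probability that $(\xi',\zeta')$ is half right.

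So $\sum_T\mathbb E_\omega[w\pi^{1/4}]\ge L^{-3}$. Since $\sum_T\mathbb E_\omega w\le1$, Hölder's inequality gives $\sum_T\mathbb E_\omega[w\pi]\ge L^{-12}$. Choose the best $(\xi',\zeta')$ for each $(T,\omega)$. With $P$-probability at least $L^{-12}$, both strings survive and this guess is half right. Given surviving $x,y$ and $T$, the conditions on $k$ and $l$ hold independently, each with probability at least $1/L$. ∎

Let $Q$ be the law of $(X,Y,T)$ conditioned on $\mathcal E$. Let $\tilde P$ be its law when $T$ is instead drawn with probability $\bar f(x)\bar g(y)$. Then
$$Q\le L^{14}P,\qquad Q\le L^{16}\tilde P .$$
So the relative entropies $D(Q\|P)$ and $D(Q\|\tilde P)$ are at most $\eta n$, where $\eta=17\varepsilon$ and $n$ is large. Under $\tilde P$, the strings $k,l$ are uniform and independent of $(x,y,T)$. Hence $\tilde P$ is invariant under flipping any one copy.

### Reduction to one copy

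Let $h=\lceil\sqrt\eta\,n\rceil$, and choose $n_1,n_2$ uniformly and independently in $\{0,\dots,h-1\}$. Choose a random copy $i$, and disjoint random sets of $n_1$ and $n_2$ other copies. Let $R$ record these choices, together with $X_j$ on the first set, $Y_j$ on the second, and both labels on all remaining copies except $i$. Every expectation below is under $Q$ and over these choices. "Small" means tending to zero as $n\to\infty$ and then $\eta\to0$.

A *view* reveals at least one label of each copy, in a prescribed pattern. Suppose $\Psi$ assigns to each pattern a number in $[0,\eta n]$. After averaging over permutations, $\Psi$ depends only on how many copies show only $X_j$ and how many show only $Y_j$. The sum over $n_1$ then telescopes, giving
$$\mathbb E\,[\Psi(R,X_i,Y_i)-\Psi(R,X_i)]\le\eta n/h\le\sqrt\eta . \tag{8}$$
The same holds with the parties exchanged. We establish four facts.

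*(a) The balance forms are small.* Take for $\Psi$ the relative entropy between $Q$ and $P$ on the view together with $T$. By (8), the chain rule and Pinsker's inequality, $Q(Y_i|X_i,R,T)$ is close on average to $P(Y_i|X_i,R,T)$. The same holds for $\tilde P$, and with the parties exchanged.

Each balance form is a linear functional of the values $f(x)g(y)$ on the edges at a single guard. We can therefore evaluate it on any law of $(X_i,Y_i)$. The forms (5) vanish on the conditional laws under $\tilde P$, by flip invariance. The forms (6) vanish on those under $P$, by (4), since the probability of $T$ is linear in the input density matrix. So every form has small expected absolute value on $Q(X_i,Y_i|R,T)$.

*(b) The input is nearly uniform.* Repeat (a) for $P$ with $T$ omitted. Under $Q(X_i,Y_i|R)$, edges sharing a label then have nearly equal probabilities on average. Since $\mathcal G$ is connected, this law is close to uniform on average.

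*(c) The transcript nearly comes from a protocol.* Write $T=(U_1,U_2,\dots)$, and take
$$\Psi=\sum_{j:\text{ Alice speaks}}I_Q(U_j;Y\mid\text{view},U_{<j}).$$
Under $P$, the strings $X$ and $Y$ are independent given the view and $U_{<j}$. So Alice's next message is conditionally independent of $Y$. Each term of $\Psi$ is therefore at most the expected relative entropy between the $Q$-law and the $P$-law of $U_j$, given $Y$, the view and $U_{<j}$. By the chain rule, $\Psi\le\eta n$. Now (8) gives
$$\mathbb E\sum_{j:\text{ Alice speaks}}I_Q(U_j;Y_i\mid X_i,R,U_{<j})\le\sqrt\eta,$$
and symmetrically for Bob.

For each value of $R$, define a protocol on single labels in which Alice speaks according to $Q(U_j|X_i,R,U_{<j})$ and Bob according to $Q(U_j|Y_i,R,U_{<j})$. The expected relative entropy between $Q(T|X_i,Y_i,R)$ and the law of this protocol's transcript is the total of the two sums just bounded. With (b), it follows that $Q(x,y,T|R)$ is close on average, in $\ell^1$, to $f_T(x)g_T(y)/|\mathcal G|$. Here $|\mathcal G|$ is the number of edges.

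*(d) Some pair of the square is nearly excluded.* The guess names a pair of the square that never occurs at copy $i$, namely $(\xi_i'+1,\zeta_i'+1)$. However, it depends on the tiles $\omega'$ of the partly revealed copies, which $R$ need not determine. These tiles have entropy $O(h)$.

Let $F$ be the set of all the other copies, so that $i$ is uniform in $F$ and $|F|\ge n/2$. Let $R_0$ consist of the partial labels and the tiles in $F$. The chain rule gives
$$\sum_{i\in F}I_Q\big(\omega';X_iY_i\mid T,R_0,(X_jY_j)_{j\in F,\,j<i}\big)=O(h).$$
So, on average over $i$, resampling $\omega'$ from these conditioning variables changes the joint law only slightly. When copy $i$ is on the square, the conditioning variables are determined by $R$ and $T$. We obtain a randomized function of $(R,T)$ naming a pair of the square that occurs with small probability. Hence $\mathbb E\min_{\text{square}}Q(x,y|R,T)$ is small.

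By (a), (c) and (d), the protocols in (c) have small average defect. Since $\varepsilon$ was arbitrary, Lemma 2(ii) shows that $\mathcal A$ is safe. ∎

## Supplementary Note 4: Proof of Theorem 3

The source first draws a *mode* $\omega$ uniformly from a list of $J$ modes: one for each test, and two more called *hide* and *prize*. It also draws independent uniform bits $k,u,m,\xi$. Its outputs are
$$X=(k,x,\xi),\qquad Y=(k,y,s),\qquad Z=(\omega,m,u+mk).$$
Here $x$ and $y$ are cells, and $s$ is an erasure symbol $\bot$ unless stated otherwise.

- In a test mode, the tested party's cell is drawn from $\mu_u$, and the other cell is the guard.
- In the hide mode, $(x,y)=(a_1,b_4)$, and $\xi$ is replaced by $u$.
- In the prize mode, $(x,y)=(a_1,b_5)$, and $s=\xi$ if $u=1$.

Put $r=I(X;Y|\omega)=1+1/(2J)$.

### Safe automata

Run the protocol of Lemma 2(i) on $(x,y)$. Let $K=(k,\xi)$ if it identifies the pair $(a_1,b_5)$, and $K=k$ otherwise. Since all tests are passed, $u$ is uniform given $(\omega,T)$, and so $I(K;Z|T)=0$. Also, $I(K;Y|T)$ is arbitrarily close to $r$. The rate $I(K;Y|T)-I(K;Z|T)$ is achievable [10], so $S\ge r$.

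### The converse

All symbols now denote strings of length $n$, and private randomness is included in $X$ and $Y$. Take a key agreement protocol, and put $K'=(K,k)$ and $\Pi=(K',T,\omega)$.

Each message lowers the conditional mutual information between $X$ and $Y$ by its own conditional mutual information with the listener's data, which include $k$. So $I(X;Y|T,\omega)\le nr-I(T;k|\omega)$. Since Alice knows $K'$ and Bob can decode it, Fano's inequality gives
$$H(K'|T,Z)\le nr-I(T;k|\omega)-I(K';Z|T,\omega)-I(X;Y|\Pi)+o(n).$$
This proves $S\le r$. Suppose $S=r$. Then there are protocols for which all three subtracted terms are $o(n)$.

*The string $u$ stays hidden.* The first two terms give $H(k|T,Z)\ge n-o(n)$. The strings $u+mk$ and $u+(1+m)k$, formed coordinatewise, add up to $k$. They have the same entropy given $(T,\omega,m)$, because $m$ is uniform and independent of the parties' data. So $H(u+mk|T,\omega,m)\ge n-o(n)$. Using the second term again,
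$$H(u|\Pi)=H(u+mk\mid\Pi,m)\ge n-o(n).$$

*The prize bits are determined.* Let $\beta_i=\xi_i$ on prize copies, and let $\beta_i$ be blank elsewhere. The third term gives $I(\beta;s|\Pi)=o(n)$. Condition on $\Pi$ and $\beta_{<i}$. On average over prize copies, $\beta_i$ and $s_i$ are then nearly independent. Also $u_i$ is nearly uniform, because $s$ determines $u$ on these copies.

If a bit is independent of its own erasure, and the erasure probability is $1/2$, then the bit is constant. By continuity and the chain rule, $H(\beta|\Pi)=o(n)$. So there is a copy $i$ with
$$H(u_i|\Pi,\beta)=1-o(1),\qquad H(\beta_i|\Pi,\beta_{\ne i})=o(1). \tag{9}$$

*One copy.* Use $(k,\omega_{\ne i},\beta_{\ne i})$ as public randomness. Given it, the parties' data on the other copies are independent, so each party can sample their own share. On copy $i$, Alice takes her input cell $x$ and a private uniform bit $\xi_i$. Bob takes his input cell $y$ and sets $s_i=\bot$. They run the key agreement, and Alice then announces $K$.

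For each value of the public randomness this is a protocol on cells, with $f(x)=\frac12\sum_\xi f(x,\xi)$. Extend it to labels by sampling a cell from $\mu_e$ on input $\alpha_e^\sigma$. The forms (6) then vanish.

Now average over the public randomness. By the first part of (9), the forms (5) contribute $o(1)$ to the defect, and the hide mode gives
$$\sum_T|f_T(a_1,0)-f_T(a_1,1)|\,g_T(b_4)=o(1).$$
The second part of (9), restricted to the prize mode with $u_i=0$, gives
$$\sum_T\min_\xi f_T(a_1,\xi)\,g_T(b_5)=o(1).$$
Together these imply $\sum_Tf_T(a_1)\min\{g_T(b_4),g_T(b_5)\}=o(1)$. So the average defect tends to zero, and $\mathcal A$ is safe by Lemma 2(ii). ∎
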